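\documentclass[11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,esint,hyperref}

\newcommand\R{\mathbb R}
\newcommand\Disc{\mathbb D}
\newcommand\M{\mathfrak M}
\newcommand\m{\mathfrak m}
\newcommand\dist{\mathrm d}
\newcommand\Ha{\mathcal H^2}
\newcommand\En{\mathcal E}
\newcommand\eps{\epsilon}
\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator\RCD{RCD}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\vol{vol}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Notation}[Definition]{Notation}
\newtheorem{question}[Definition]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}

\begin{document}

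\title{Compact two-dimensional RCD-spaces are Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\RCD(K,N)$-spaces of essential dimension $2$, where $N$ is finite but arbitrary. We prove that every compact space of this kind is a limit of smooth weighted surfaces satisfying almost the same curvature and dimension bounds, and we deduce that it is a Ricci limit space. We then show that, for every $N$, the moduli space of $\RCD(0,N)$-structures on a compact surface other than the disc is empty or contractible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $\RCD(K,N)$ condition is a synthetic way to say that a space has Ricci curvature at least $K$ and dimension at most $N$. It holds on Ricci limit spaces, i.e.\ on measured Gromov--Hausdorff (mGH) limits of Riemannian manifolds of a fixed dimension with a uniform lower Ricci bound. A central problem of the theory is to decide how far the converse is true. It is false if the dimension of the manifolds is prescribed: the suspension of $\R\mathbb P^2$ is an $\RCD(2,3)$-space, whereas non-collapsed limits of $3$-manifolds are manifolds \cite{ST}. If collapsing is allowed, then the problem is, to our knowledge, open.

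It is understood in essential dimension $1$ \cite{KL} and when $N=2$. In the latter case, Lytchak and Stadler \cite{LS} showed that two-dimensional $\RCD(K,2)$-spaces are Alexandrov surfaces, whose smoothing is classical (see \cite{Richard}). Their theorem is also the main input of Navarro's proof \cite{Nav} that moduli spaces of $\RCD(0,2)$-structures are contractible.

When $N>2$, spaces of essential dimension $2$ can be much wilder. Their Gauss curvature need not be bounded below, and their Hausdorff dimension can exceed $2$ \cite{PW,DHPW}. Bru\`e and Deng \cite{BD} recently proved that they are topological surfaces, possibly with boundary. The analogous statement fails in higher essential dimension \cite{HNW,Zhou}. This leads to two questions.

\begin{question}\label{q1}
Is every compact $\RCD(K,N)$-space of essential dimension $2$ a limit of smooth spaces with Ricci curvature bounded below?
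\end{question}

\begin{question}\label{q2}
Does the moduli space of $\RCD(0,N)$-structures on a compact surface remain contractible when $N>2$?
\end{question}

\subsection{Basic definitions}

Throughout, $K\in\R$, $N\in(2,\infty)$, $q\coloneqq N-2$, and measures have full support. We refer to \cite{Gig18} for $\RCD$-spaces and their calculus. A point is \emph{$k$-regular} if all its tangent cones are $\R^k$. The \emph{(essential) dimension} is the unique $k$ such that almost every point is $k$-regular \cite{BS}.

\begin{Definition}[\cite{MN}]
Given a compact topological space $X$, the moduli space $\M_{0,N}(X)$ consists of the isomorphism classes of $\RCD(0,N)$-spaces homeomorphic to $X$, with the mGH topology.
\end{Definition}

\begin{Definition}
A \emph{smooth weighted surface} is a Riemannian surface $(\Sigma,g)$ with a measure $\theta\vol_g$, where $\theta=e^\ell$ is smooth. Denoting $K_g$ the Gauss curvature, we set $\Ric_N\coloneqq K_g\,g-\Hess\ell-q^{-1}d\ell\otimes d\ell$.
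\end{Definition}

A compact smooth weighted surface with convex boundary and $\Ric_N\geq Kg$ is an $\RCD(K,N)$-space \cite{Han20}. In a conformal chart, write $g=e^{2u}|dz|^2$ and $v\coloneqq u+\ell/2$. Then $\Ric_N$ is equal to:
\begin{equation}\label{eq:R}
\mathcal R(v,\ell)\coloneqq-(\Delta_0v)I-\big(D^2\ell-Dv\otimes D\ell-D\ell\otimes Dv+D\ell\otimes D\ell\big)^\circ-q^{-1}D\ell\otimes D\ell,
\end{equation}
where $D$ and $\Delta_0$ are Euclidean and $^\circ$ is the trace-free part. If $\Delta_0v$ is a measure, then $Dv$ lies in the Lorentz space $L^{2,\infty}_\loc$. Hence, \eqref{eq:R} makes sense as soon as $D\ell\in L^{2,1}_\loc$.

\begin{Definition}
A pair $(v,\ell)$ of functions on a planar domain is \emph{$(K,N)$-admissible} when:
\begin{itemize}
\item[(i)] $-\Delta_0v$ is a Radon measure whose atoms are smaller than $2\pi$,
\item[(ii)] $\ell$ is continuous and $D\ell\in L^{2,1}_\loc$,
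\item[(iii)] $\mathcal R(v,\ell)\geq Ke^{2u}I$ as distributions, where $u\coloneqq v-\ell/2$.
\end{itemize}
An open subset of a geodesic metric measure space $(X,\dist,\m)$ is \emph{admissible} if it is covered by charts in which, for some admissible pair, $\m=e^{2v}dz$ and $\dist$ is locally the length distance of $e^{2u}|dz|^2$.
\end{Definition}

\subsection{Main results}

The first two theorems answer Question \ref{q1}.

\begin{Theorem}\label{th:smooth}
Let $X$ be a compact $\RCD(K,N)$-space of dimension $2$, and let $\eps>0$. There is a smooth weighted surface with convex (possibly empty) boundary which is homeomorphic to $X$, is $\eps$-close to $X$ in the mGH sense, and satisfies $\Ric_{N+\eps}\geq K-\eps$. If $X$ has no boundary, then we can ask that $\Ric_N\geq K-\eps$.
\end{Theorem}

\begin{Theorem}\label{th:limit}
Let $X$ be a compact $\RCD(K,N)$-space of dimension $2$, and let $n\geq4$ be an integer larger than $N$. Then $X$ is the mGH limit of closed Riemannian $n$-manifolds $M_i$ with $\Ric_{M_i}\geq K-1/i$, endowed with constant multiples of their volume measures.
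\end{Theorem}

Both rest on the following analytic description, which plays for $N>2$ the role of the Lytchak--Stadler theorem.

\begin{Theorem}\label{th:adm}
The interior of an $\RCD(K,N)$-space of dimension $2$ is $(K,N)$-admissible. A geodesic metric measure space homeomorphic to a closed surface is an $\RCD(K,N)$-space if and only if it is $(K,N)$-admissible.
\end{Theorem}

Our last result answers Question \ref{q2} for every surface but one.

\begin{Theorem}\label{th:moduli}
If $X$ is a compact surface other than the disc, then $\M_{0,N}(X)$ is empty or contractible.
\end{Theorem}

\begin{Remark}
Theorems \ref{th:smooth} and \ref{th:limit} cover the disc, including the examples whose boundary has Hausdorff dimension larger than $2$. However, our contraction does not preserve the convexity of the boundary, and we leave the contractibility of the moduli space of the disc open for $N>2$.
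\end{Remark}

\subsection{Sketch of the proofs}

The trace of (iii) reads:
\begin{equation}\label{eq:trace}
\mu\coloneqq-\Delta_0v-Ke^{2u}\geq|D\ell|^2/2q.
\end{equation}
Thus, on a smooth surface, the conformal metric $\theta g$ has curvature at least $K/\theta$, and the Gauss--Bonnet formula bounds the energy of $\log\theta$. The difficulty is to recover this on a space whose density $\theta=d\m/d\Ha$ might degenerate on a dense set.

\smallskip\paragraph{\textbf{Almost flat balls}} We descend through the level sets of the Jacobian of a harmonic chart. A local argument shows that the energy grows at most by a fixed factor from one level to the next. A Gauss--Bonnet inequality, whose error term is superlinear in the energy, then wins this factor back.

\smallskip\paragraph{\textbf{The remaining interior points}} Geodesics avoid them, but they could still form a Cantor set on which $\theta$ vanishes. We exclude this with an isoperimetric problem in which length is unweighted and area is measured by $\theta^{-1}\Ha$. For this choice, the weight enters the second variation only through $\Ric_N$.

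\smallskip\paragraph{\textbf{Smoothing and contractibility}} Mollifying an admissible pair produces an error which is small in $L^1$, and we remove it by a conformal change. The contraction comes from the fact that, for $K=0$ and fixed $v$, condition (iii) is convex in $\theta^{1+1/q}$.

\smallskip
Several ingredients are borrowed. The renormalisation of harmonic charts at each scale is due to Cheeger and Naber \cite{CN}, and the superlinear estimate is in the spirit of Wente \cite{Wente}. Versions of the identity $\langle\nabla\log\theta,\nabla f\rangle=\Delta f-\tr\Hess f$ appear in \cite{BGHZ,BG,Ren}; we prove the one that we need. The first inequality in \eqref{eq:jacobi} is that of Wylie and Yeroshkin \cite{WY}, and our use of the second variation follows Bavard and Pansu \cite{BP}. Dimension $2$ along geodesics was exploited through splitting in \cite{BD}. The warped products come from \cite{Lott,PW,DHPW}.

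\subsection*{Organisation of the paper} Section \ref{sec:prel} gathers known results. In Section \ref{sec:adm}, we smooth admissible surfaces. Sections \ref{sec:eps} and \ref{sec:int} prove Theorem \ref{th:adm}. Theorems \ref{th:smooth} and \ref{th:limit} are proved in Section \ref{sec:approx}, and Theorem \ref{th:moduli} in Section \ref{sec:moduli}.

\section{Preliminaries}\label{sec:prel}

We denote $c,C$ positive constants, and $\Psi(\delta)$ a quantity that tends to $0$ with $\delta$. We write $P_t$ for the heat flow and $dA$ for $d\Ha$.

\subsection{RCD-spaces}

We use the compactness and stability of the $\RCD$ condition, the splitting theorem \cite{Gig13}, and the following facts.

\begin{itemize}
\item[(R1)] The dimension is lower semicontinuous \cite{Kit}. A space that has dimension $1$, or that has a $1$-regular point, is a line, a half-line, a segment or a circle \cite{KL}. In dimension $2$, we have $\m=\theta\Ha$ on a rectifiable set of full measure, where $\theta(x)\in(0,\infty)$ is the limit as $r\to0$ of $\theta_{x,r}\coloneqq\m(B_r(x))/\pi r^2$ \cite{AHT}.

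\item[(R2)] The doubling and Poincar\'e inequalities hold locally. So do the maximum principle, the mean value and weak Harnack inequalities \cite{BB}, and Gaussian heat kernel bounds \cite{JLZ}. Functions with bounded Laplacian are locally Lipschitz \cite{Jiang}. If $f$ is bounded, $\Delta f\geq-a$, and $M(r)$ is the essential supremum of $f$ on $B_r(x)$, then the weak Harnack inequality gives:
\begin{equation}\label{eq:harnack}
\fint_{B_r(x)}(M(4r)-f)\,d\m\leq C\big(M(4r)-M(r)+ar^2\big).
\end{equation}
In particular, every point is a Lebesgue point of $f$, and the Lebesgue value is upper semicontinuous.

\item[(R3)] Let pointed $\RCD(-\eps_i,N)$-spaces $X_i$ converge to $X$, with $\eps_i\to0$. Consider maps to $\R^k$, defined on larger and larger balls and vanishing at the base points, whose Laplacians tend to $0$ uniformly and whose Gram matrices tend to $I$ in $L^1_\loc$. Then $X$ splits off $\R^k$ and the maps subconverge to the projection. If $k=2=\dim X_i$, then $X=\R^2$ by (R1). Conversely, if $X=\R^2$, then there are harmonic maps of this kind whose Hessians tend to $0$ in $L^2_\loc$ (see \cite{BNS}).

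\item[(R4)] If $\Delta f$ is Lipschitz, then $\frac12\Delta|\nabla f|^2\geq|\Hess f|^2+K|\nabla f|^2+\langle\nabla f,\nabla\Delta f\rangle$. In dimension $2$, define a measurable field $b$ by $\langle b,Y\rangle=\dv Y-\tr\nabla Y$. By \cite{Gig18,Han18}, every $Y\in H^{1,2}_H(TX)$ satisfies:
\begin{equation}\label{eq:bochner}
Q(Y)\coloneqq\int(\dv Y)^2+(\curl Y)^2\,d\m\geq\int|\nabla Y|^2+K|Y|^2+q^{-1}\langle b,Y\rangle^2\,d\m.
\end{equation}
Bounded fields in $H^{1,2}_H$ form a module over $W^{1,2}\cap L^\infty$, and $\dv Y$ and $\nabla Y$ vanish a.e.\ on $\{Y=0\}$ (see Section 2 of \cite{BG}).

\item[(R5)] By the Bishop--Gromov inequality, a set $Z$ of bounded diameter such that $\m(X\setminus Z)\leq\delta\m(Z)$ is $\Psi(\delta)$-dense.
\end{itemize}

\begin{Lemma}\label{lem:dim}
An $\RCD(K,N)$-space homeomorphic to a surface has dimension $2$.
\end{Lemma}

\begin{proof}
By (R1), the dimension is at least $2$. If it were at least $3$, we could embed the complete graph on five vertices in a Euclidean tangent cone and lift its edges to broken geodesics in a small ball. Disjoint edges would have disjoint lifts. This is impossible in the plane, by the van Kampen--Flores theorem.
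\end{proof}

\subsection{Potential theory in the plane}

\begin{itemize}
\item[(P1)] The logarithmic potential $w$ of a measure of total variation $a$ satisfies $\|Dw\|_{2,\infty}\leq Ca$, and $e^{p|w|}$ is locally integrable, with uniform bounds, if $pa<4\pi$ \cite{BM}. We also have $\|fg\|_1\leq C\|f\|_{2,\infty}\|g\|_{2,1}$, and the oscillation of $\ell$ on a disc is at most $C\|D\ell\|_{2,1}$.

\item[(P2)] Set $\mathsf EB\coloneqq(\partial_1B_1-\partial_2B_2,\partial_1B_2,\partial_2B_1)$. This is equivalent to the symmetric gradient of the rotated field $B^\perp$. Hence, by \cite{SV}, compactly supported fields satisfy $\|B\|_{2,1}\leq C|\mathsf EB|(\R^2)$.

\item[(P3)] Let $-\Delta_0v=\mu^+-\mu^-$, where $\mu^\pm\geq0$, the atoms of $\mu^+$ are smaller than $2\pi$, and $\mu^-$ has none. Then $e^{2v}|dz|^2$ defines a length distance with area measure $e^{2v}dz$. Its tangent cone at $z$ is flat with angle $2\pi-\mu^+(\{z\})$. Locally, small balls have area at most $4r^2$, and a quadratic isoperimetric inequality holds. Isometries between such metrics are conformal. If $v_k\to v$ in $L^1_\loc$ and $\mu_k^\pm\to\mu^\pm$ weakly, then the distances converge locally uniformly and the isoperimetric constants are uniform. For all this, see \cite{Res}.
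\end{itemize}

\section{Admissible surfaces}\label{sec:adm}

Let $(v,\ell)$ be admissible. By (P1), $e^{2u}\in L^p_\loc$ for some $p>1$. Hence, by \eqref{eq:trace}, $v$ is the sum of a superharmonic function and a continuous one, and (P3) applies to it. Explicitly, (iii) says that, in any orthonormal coordinates and for any test function $W\geq0$:
\begin{multline}\label{eq:weak}
\int DW\cdot Dv+\tfrac12(\ell_1W_1-\ell_2W_2)+W(\ell_1v_1-\ell_2v_2)-\tfrac12W(\ell_1^2-\ell_2^2)\,dz\\ \geq\int W\big(Ke^{2u}+q^{-1}\ell_1^2\big)dz.
\end{multline}

The next lemma will allow us to recognise the distance from the Sobolev calculus.

\begin{Lemma}\label{lem:dist}
If $(v,\ell)$ is admissible, then a continuous function $f$ is locally $1$-Lipschitz for $e^{2u}|dz|^2$ if and only if $f\in W^{1,2}_\loc$ and $|Df|\leq e^u$ a.e.
\end{Lemma}

\begin{proof}
The direct implication is clear. For the converse, split the measure $\mu$ into its parts inside and outside $B_{2\eps}(z)$ and apply (P1) to the first. This shows that the mollification of $e^u$ at scale $\eps$ is locally at most $Ce^{u(z)}$, and that it converges to $e^{u(z)}$ unless $z$ is an atom. We integrate the gradient of the mollification of $f$ along a curve and conclude by dominated convergence.
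\end{proof}

\begin{Proposition}\label{prop:smooth}
Let $U$ be a compact subset of an admissible open set. There are smooth weighted metrics $(g_k,\theta_k)$ on a neighbourhood of $U$ such that $\Ric_N\geq K-1/k$, $\theta_k\to\theta$ uniformly, $\vol_{g_k}\to\Ha$ in total variation, and the length distances converge locally uniformly. Short loops satisfy a quadratic isoperimetric inequality uniformly in $k$.
\end{Proposition}

\begin{proof}
By (P3), the admissible charts form a conformal atlas. Embed a neighbourhood of $U$ conformally in a closed Riemannian surface $(\Sigma,g_0)$ and write $u,v$ relative to $g_0$. This adds the term $K_{g_0}g_0$ to \eqref{eq:R}. Cut off $v$ and $\ell$ away from $U$, mollify them in conformal charts, and glue the results with a partition of unity to obtain $(v_\eps,\ell_\eps)$. The functions $u_\eps\coloneqq v_\eps-\ell_\eps/2$ are uniformly bounded below, and $e^{2u_\eps}$ is bounded in $L^p$ by Jensen's inequality.

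The second order part of \eqref{eq:R} has constant coefficients in conformal charts. Hence, it commutes with this procedure up to errors tending to $0$ in $L^1$. The other terms converge in $L^1$, since $D\ell_\eps$ converges in $L^{2,1}$, while $Dv_\eps$ converges in $L^1$ and is bounded in $L^{2,\infty}$. Therefore, near $U$:
$$
\mathcal R(v_\eps,\ell_\eps)\geq(Ke^{2u_\eps}-E_\eps)g_0,
$$
where $E_\eps\geq0$ is smooth and $\|E_\eps\|_1\to0$.

Fix $\eta>0$. We look for $F\geq0$ in $L^1(\Sigma)$ such that $w\coloneqq(\lambda-\Delta_0)^{-1}F\geq0$ satisfies:
$$
F=E_\eps+|Dw||D\ell_\eps|+\Big(\lambda w+\big(|K|(e^{2w}-1)-\eta\big)e^{2u_\eps}\Big)_+.
$$
As a function of $F\in L^1$, the second term has Lipschitz constant at most
$$
C\|D\ell_\eps1_{\{|D\ell_\eps|>M\}}\|_{2,1}+CM\lambda^{-1/2}.
$$
We fix $M$, and then $\lambda$, so that this is at most $1/4$ for all $\eps$. The third term vanishes where $w\leq c(\eta,\lambda)$. If $\|F\|_1\leq\rho$ and $\rho\to0$, then the complement of this set has measure $O(\rho)$, and $e^{2w}$ is bounded in any given $L^s$, $s<\infty$. Moreover, $F\mapsto w$ is bounded from $L^1$ to $L^s$. By H\"older's inequality, the third term is $1/4$-Lipschitz on $\{\|F\|_1\leq\rho\}$ for small $\rho$.

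Thus, for small $\eps$, there is a fixed point with $\|F\|_1\leq2\|E_\eps\|_1$. By elliptic regularity, $w\in C^2$. Near $U$, we obtain:
$$
\mathcal R(v_\eps+w,\ell_\eps)\geq\big(Ke^{2u_\eps}-E_\eps+F-\lambda w-|Dw||D\ell_\eps|\big)g_0\geq(K-\eta)e^{2(u_\eps+w)}g_0.
$$
We finally approximate $w$ in $C^2$ by a smooth function. As $\eps\to0$, we have $\Delta_0w\to0$ in $L^1$ and $e^{2w}\to1$ in every $L^s$. The convergence statements follow from (P3) and the uniform convergence of $\ell_\eps$.
\end{proof}

\section{Almost flat balls}\label{sec:eps}

In this section and the next one, $(X,\dist,\m)$ is an $\RCD(K,N)$-space of dimension $2$.

\begin{Definition}
A ball $B_r(x)$ is \emph{$\eps$-flat} if $r^2|K|\leq\eps$ and $(X,r^{-1}\dist,r^{-2}\theta_{x,r}^{-1}\m,x)$ is $\eps$-close to the Euclidean plane in the pointed mGH sense.
\end{Definition}

\begin{Theorem}\label{th:eps}
Given $\eta>0$, there are $\eps,\rho>0$, depending only on $N$ and $\eta$, with the following property. If $B_r(x_0)$ is $\eps$-flat, then $B_{\rho r}(x_0)$ is admissible and $|\log(\theta/\theta_{x_0,r})|\leq\eta$ on it. Moreover, there is an open embedding $B_r(x_0)\to\R^2$ with distortion at most $\eta r$.
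\end{Theorem}

\begin{Remark}
The introduction of \cite{BD} remarks that closeness to the plane need not propagate to smaller scales. The proof below shows that it does propagate, with a loss in the constant, for $\eps$-flat balls of a space which itself has dimension $2$.
\end{Remark}

We normalise $r=1$ and $\theta_{x_0,1}=1$, and write $B_R=B_R(x_0)$. We choose in turn $1\gg\delta\gg\delta_1\gg\eps$. The constants $c,C$ depend only on $N$, and $\Psi(\eps)$ may depend on $\delta$. By (R3), there is a harmonic map $y\colon B_{100/\delta}\to\R^2$ with $y(x_0)=0$ whose Gram matrix $G$ satisfies $\int|G-I|+|\Hess y|^2\,d\m\leq\Psi(\eps)$. By (R2) and (R4), $G$ is defined everywhere and $J\coloneqq\sqrt{\det G}$ is upper semicontinuous.

\begin{Notation}
On $\{J>0\}$, define an oriented orthonormal coframe $(e^1,e^2)$ and functions $\lambda$, $\tau_1$, and $\tau_2>0$ by:
$$
dy_1=e^\lambda e^1,\qquad dy_2=e^\lambda(\tau_1e^1+\tau_2e^2).
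$$
Thus, $J=e^{2\lambda}\tau_2$. We view $\tau$ as a map to the hyperbolic plane. Setting $\alpha\coloneqq d\tau_1/\tau_2$ and $\beta\coloneqq d\tau_2/\tau_2$, we have $|\nabla\tau|^2=|\alpha|^2+|\beta|^2$, and $\alpha\wedge\beta$ is the pull-back of the area form. We denote:
$$
\En(U)\coloneqq\int_U\big(|\nabla\tau|^2+|\nabla\log J|^2\big)\theta^{-1}d\m=\frac12\int_U|G^{-1/2}\,\nabla G\,G^{-1/2}|^2\,\theta^{-1}d\m.
$$
\end{Notation}

The energy $\En$ is unchanged if we compose $y$ with a linear isomorphism. Where $G$ is comparable to $I$, $|\nabla G|$ is comparable to $|\Hess y|$, by the Koszul formula.

\subsection{Good points}

\begin{Notation}
Set $G_{x,r}\coloneqq\fint_{B_r(x)}G\,d\m$, $J_{x,r}\coloneqq\sqrt{\det G_{x,r}}$, and $y_{x,r}\coloneqq G_{x,r}^{-1/2}(y-y(x))$. Given $x\in B_{10}$ and $r\leq1$, the pair $(x,r)$ is \emph{good} if $G_{x,s}$ is invertible and $s^2\fint_{B_s(x)}|\Hess y_{x,s}|^2d\m\leq\delta$ for every $s\in[r,1/\delta]$. The point $x$ is \emph{good} if $(x,r)$ is good for every $r\leq 1$.
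\end{Notation}

\begin{Lemma}\label{lem:good}
Let $(x,r)$ be good. Write $\tilde y=y_{x,r}$, denote $\tilde G$ its Gram matrix, and set $\tilde J=J/J_{x,r}$.
\begin{itemize}
\item[(i)] On $B_{100r}(x)$, the map $\tilde y$ is a GH $\Psi(\delta)r$-approximation to a Euclidean disc, $\tilde G\leq2I$, and $\fint|\tilde G-I|\,d\m\leq\Psi(\delta)$.
\item[(ii)] If $B=B_r(x')$ and $\dist(x,x')\leq20r$, then $\int_B|\Hess\tilde y|^2d\m\leq C\int_{2B\cap\{\tilde J>1/2\}}|\Hess\tilde y|^2d\m$.
\item[(iii)] If $x'\in B_{50r}(x)$, $\tilde J(x')\geq a>0$, and $\rho\leq r$, then $C(a)^{-1}\leq\theta_{x',\rho}/\theta_{x,r}\leq C(a)$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) By the Poincar\'e inequality, the Gram matrix of $y_{x,s}$ is $C\sqrt\delta$-close to $I$ in mean on $B_s(x)$, for $s\in[r,1/\delta]$. Hence, $G_{x,s}$ changes by a factor $1+O(\sqrt\delta)$ when $s$ is doubled. We conclude by (R3) and the mean value inequality.

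(ii) Let $\chi$ be a Lipschitz function of $\tilde J$, equal to $1$ on $\{\tilde J\leq1/2\}$ and to $0$ on $\{\tilde J\geq3/4\}$. Let $\phi$ be a cut-off function between $B$ and $2B$. We test the Bochner inequality for $\tr\tilde G$ with $\phi^2\chi^2$. Since $|\nabla\tilde G|\leq C|\Hess\tilde y|$, we obtain:
$$
\int_B\chi^2|\Hess\tilde y|^2d\m\leq C\int_{2B}|\nabla\chi|^2+r^{-2}\chi^2\,d\m\leq C\int_{2B}|\nabla\chi|^2d\m.
$$
The last step is the Poincar\'e inequality, as $\chi$ vanishes on half of $2B$ by (i). Since $|\nabla\chi|\leq C|\Hess\tilde y|1_{\{\tilde J>1/2\}}$, this proves (ii).

(iii) Here, constants may depend on $a$. Let $\rho_j=2^{-j}r$, let $\tilde G_j$ be the mean of $\tilde G$ on $B_{\rho_j}(x')$, and let $\varepsilon_j$ be the mean of $|\tilde G-\tilde G_j|$ on this ball. Apply \eqref{eq:harnack} to the functions $\tilde G(\xi,\xi)$, $\xi\in\R^2$. The right-hand sides telescope, so $\sum\varepsilon_j\leq C$. By the mean value inequality, $cI\leq\tilde G_j\leq2I$.

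Set $y^j\coloneqq\rho_j^{-1}\tilde G_j^{-1/2}(\tilde y-\tilde y(x'))$. Fix a radial bump function $\zeta$ supported in the unit disc and equal to $1$ near $0$, and set:
$$
\Theta_j\coloneqq\rho_j^{-2}\int_{B_{4\rho_j}(x')}\zeta(y^j)\,d\m.
$$
By doubling, $\Theta_j$ is comparable to $\theta_{x',\rho_j}$, hence to $\Theta_{j+1}$. By (R3) and $\sum\varepsilon_j\leq C$, the map $\rho_jy^j$ has distortion at most $\rho_j/10$ on $B_{4\rho_j}(x')$ for all but $C$ indices $j$. Take such a $j\geq2$. Since $\zeta-4\zeta(2\,\cdot)$ is radial with mean zero, it is equal to $\Delta_0\eta$ for some $\eta$ supported in the unit disc. Then $\eta(y^j)$ has compact support in $B_{4\rho_j}(x')$, and the integral of its Laplacian vanishes. Since $y^j$ is harmonic, this gives:
$$
\Big|\fint_{B_{4\rho_j}(x')}\zeta(y^j)-4\zeta(2y^j)\,d\m\Big|\leq C\varepsilon_{j-2}.
$$
In addition, $y^{j+1}=2(I+O(\varepsilon_j))y^j$. Therefore, $|\Theta_{j+1}/\Theta_j-1|\leq C\varepsilon_{j-2}$, and $\sum|\log(\Theta_{j+1}/\Theta_j)|\leq C$.
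\end{proof}

We record four consequences. First, $(x,1)$ is good for all $x\in B_{10}$. Hence, by (iii), $\m$ is comparable to $\Ha$ on each set $B_{20}\cap\{J\geq a\}$, and $\theta^{-1}d\m=dA$ there.

Second, if $x$ is good and $x'\in B_{10}$, then (i) at the scale $\dist(x,x')/20$ shows that:
\begin{equation}\label{eq:inj}
y(x')\neq y(x)\text{ if }x'\neq x,\qquad|y(x')-y(x)|\geq cJ(x)\,\dist(x,x').
\end{equation}

Third, by (ii) and (iii), if $(x,r)$ is good, then so is $(x,r/2)$ provided that:
\begin{equation}\label{eq:next}
\En\big(B_{2r}(x)\cap\{J_{x,r}/2<J\leq2J_{x,r}\}\big)\leq c\delta.
\end{equation}
This uses dimension $2$, through the identity $r^2/\m(B_r(x))=1/\pi\theta_{x,r}$.

Finally, (i) gives $J_{x,r}\geq J(x)/2$ for good pairs. Iterating \eqref{eq:next}, we obtain the second half of the following statement from the first:
\begin{equation}\label{eq:top}
\En(B_{20}\cap\{J\geq1/64\})\leq\Psi(\eps),\quad\text{and all points of }B_{10}\cap\{J\geq1/16\}\text{ are good.}
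\end{equation}

\subsection{A Gauss--Bonnet inequality}

\begin{Definition}
A function $W\in W^{1,2}\cap L^\infty$ is \emph{tame} if there is $\chi\in W^{1,2}(X;[0,1])$ with compact support in $B_{10}$ such that $\chi=1$ on $\{W\neq0\}$, all points of $\{\chi\neq0\}$ are good, and $J$ is bounded away from $0$ on $\{\chi\neq0\}$.
\end{Definition}

Multiplication by a smooth function of $G$ preserves tameness.

\begin{Lemma}\label{lem:tame}
Let $W$ be tame. Then $W\theta^a$ is tame for every $a\in\R$, and its gradient is given by the Leibniz rule with $\nabla\log\theta=b$. Moreover, $\int dW\wedge df=0$ for every smooth function $f$ of $G$, where $2$-forms are integrated against $dA$.
\end{Lemma}

\begin{proof}
By \eqref{eq:inj}, $y$ is bi-Lipschitz on $Z\coloneqq\{\chi\neq0\}$. By the area formula, it pushes $\m|_Z$ to a measure with density $\sigma=\theta/J$, which is bounded above and below on $y(Z)$. We identify functions vanishing outside $Z$ with functions on $\R^2$ vanishing outside $y(Z)$.

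Let $V_i\coloneqq\sum_j(G^{-1})_{ij}\nabla y_j$. If $h\in W^{1,2}\cap L^\infty$ vanishes outside $Z$ and $\eta$ is smooth on $\R^2$, then:
$$
\int h\sigma\,\partial_i\eta\,dy=\int h\,V_i(\eta\circ y)\,d\m=-\int\eta\,(V_ih+h\dv V_i)\,\sigma\,dy.
$$
Thus, $h\sigma\in W^{1,2}(\R^2)$ and $\partial_i(h\sigma)=(V_ih+h\dv V_i)\sigma$. Take $h=\chi$ and approximate $\chi\sigma$ in $W^{1,2}(\R^2)$ by smooth functions. We see that $W\sigma^a$ is tame, with $V_i\log\sigma=\dv V_i$. Differentiating $G^{-1}$ and using $\langle b,\nabla y_j\rangle=-\tr\Hess y_j$, we find $\dv V_i=\langle b,V_i\rangle-V_i\log J$. Hence, $\nabla\log\theta=b$.

Now take $h=W$ and $h=\chi f$, and divide $h\sigma$ by $\max\{\chi\sigma,\inf_Z\sigma\}$. It follows that $W\in W^{1,2}(\R^2)$, that $f$ agrees on $\{\chi=1\}$ with a function in $W^{1,2}(\R^2)$, and that $\partial_i=V_i$ for both. The last claim is then the vanishing of the integral of a planar Jacobian.
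\end{proof}

Let $\omega\coloneqq\langle\nabla e_1,e_2\rangle$. Consider a unit field $T=\cos\vartheta\,e_1+\sin\vartheta\,e_2$ such that multiplication by $e^{i\vartheta}$ preserves tameness, and set $\omega^T\coloneqq\omega+d\vartheta$.

\begin{Lemma}\label{lem:GB}
Let $W\geq0$ be tame. Denoting components in the frame $(T,T^\perp)$ by subscripts, we have:
\begin{equation}\label{eq:frame}
\int dW\wedge\omega^T+\int b_1W_1+W(b_1\omega^T_2+b_2\omega^T_1)\,dA\geq\int W(K+q^{-1}b_1^2)\,dA.
\end{equation}
Moreover:
\begin{multline}\label{eq:GB}
\int\langle\nabla W,\nabla\log J\rangle+q^{-1}W|\nabla\tau|^2\,dA\\ \leq C\int|\nabla W||\nabla\tau|\,dA\,\Big(\int_{\{W>0\}}|\nabla\tau|^2dA\Big)^{1/2}+2\eps\int W\,dA.
\end{multline}
\end{Lemma}

\begin{proof}
For $Y=\rho T$ and $P=\rho^2$, we have $\nabla Y=d\rho\otimes T+\rho\,\omega^T\otimes T^\perp$. Therefore:
$$
(\dv Y)^2+(\curl Y)^2-|\nabla Y|^2=P_1\omega^T_2-P_2\omega^T_1+b_1P_1+2Pb_1\omega^T_2+Pb_1^2.
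$$
We insert $P=W/\theta$ in \eqref{eq:bochner} and use Lemma \ref{lem:tame}. This gives \eqref{eq:frame} when $W$ is the square of a tame function. The general case follows by applying it to $W^2/(W+t)$ and letting $t\to0$.

Now take $T=e_1$. The symmetry and the traces of $\Hess y_1$ and $\Hess y_2$ give:
\begin{equation}\label{eq:structure}
\omega_1=\lambda_2,\qquad\omega_2=-\lambda_1-b_1,\qquad b_1=\beta_1-\alpha_2,\qquad b_2=-\alpha_1-\beta_2.
\end{equation}
Identifying $2$-forms with functions, we deduce that:
$$
|b|^2=|\nabla\tau|^2+2\,\alpha\wedge\beta,\qquad2\,dW\wedge\omega+\langle b,\nabla W\rangle=-\langle\nabla W,\nabla\log J\rangle+dW\wedge\alpha.
$$
Add the inequalities \eqref{eq:frame} for $e_1$ and $e_2$. By Lemma \ref{lem:tame}, $\int dW\wedge\alpha=-\int W\alpha\wedge\beta$. Hence, the left-hand side of \eqref{eq:GB} is at most $C|\int W\alpha\wedge\beta|+2\eps\int W\,dA$.

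Let $\nu$ be the image of the signed measure $W\alpha\wedge\beta$ under $\tau$. For every smooth $1$-form $\xi$ on the hyperbolic plane, Lemma \ref{lem:tame} gives $\int W\tau^*d\xi=-\int dW\wedge\tau^*\xi$. Thus, $\nu$ has a compactly supported $BV$ density with total variation at most $\int|\nabla W||\nabla\tau|\,dA$. By the Sobolev inequality, the $L^2$ norm of this density satisfies the same bound up to a constant. By the area formula, $\nu$ is concentrated on a set of area at most $\int_{\{W>0\}}|\nabla\tau|^2dA$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Induction on the level sets}

\begin{Proposition}\label{prop:ind}
There is an open set $O$, with $B_1\subset O\subset B_4$, such that for every $t>0$:
\begin{equation}\label{eq:ind}
\int_{O\cap\{J>t\}}|\nabla\tau|^2dA\leq\delta_1,\qquad\int_{O\cap\{t<J<2t\}}|\nabla\log J|^2dA\leq\delta_1.
\end{equation}
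Moreover, all points of $O$ are good, $\Ha(O\cap\{J=0\})=0$, and $\int_O(\theta^8+\theta^{-8})\,dA\leq C$.
\end{Proposition}

\begin{proof}
Let $\chi(t)$ be $0$ for $t\leq1$, $\log_2t$ on $[1,2]$, and $1$ for $t\geq2$. Let $\phi$ be a cut-off function between $B_4$ and $B_5$.

\underline{Choice of $O$.} View the tame function $\phi\chi(4J)$ as an element of $W^{1,2}(\R^2)$, as in Lemma \ref{lem:tame}. On the disc of radius $3$, it has energy $\Psi(\eps)$ and is equal to $1$ on a set of measure at least $c$. Hence, it is positive a.e.\ on some circle $\{|y|=R\}$ with $R\in(2,3)$. This circle lies in the compact set $y(\overline B_5\cap\{J\geq1/4\})$. Set $O\coloneqq B_{10}\cap\{|y|<R\}$. By \eqref{eq:inj}, we have $J\geq1/4$ on $\partial O$.

By \eqref{eq:top}, \eqref{eq:ind} holds for $t\geq1/64$. We assume that it holds for $t\geq s$, where $s\leq1/64$ is a power of $2$, and prove it for $t\geq s/2$.

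\underline{Step 1.} The points of $O\cap\{J\geq4s\}$ are good. Indeed, let $x$ be such a point and let $(x,r)$ be good. If $J_{x,r}\geq1/16$, then \eqref{eq:next} follows from \eqref{eq:top}. Otherwise, $J<1/8$ on $B_{2r}(x)$, so this ball lies in $O$. Then \eqref{eq:next} follows from \eqref{eq:ind}, because $J_{x,r}\geq2s$.

\underline{Step 2.} Cover the open set $U\coloneqq O\cap\{J<4s\}$ by Whitney balls $B^i=B_{r_i}(x_i)$, with $10r_i=\dist(x_i,X\setminus U)$, such that the balls $2B^i$ have bounded overlap. A point $x_i'\notin U$ nearest to $x_i$ is good and satisfies $J(x_i')\geq4s$. By Lemma \ref{lem:good}(i), we have $2s\leq J_{x_i',r_i}\leq8s$. Hence, (ii) and (iii) give:
$$
\En(B^i\cap\{J>s/32\})\leq C\En(2B^i\cap\{J>s\}).
$$
Summing over $i$, we obtain $\En(U\cap\{J>s/32\})\leq C\delta_1$. As in Step 1, it follows that the points of $O\cap\{J\geq s/8\}$ are good.

Let $a(s)$ be the integral of $(\theta^8+\theta^{-8})\,dA$ over $O\cap\{s/2<J\leq s\}$. By (i), the set $\{J\leq s\}$ occupies a fraction $\Psi(\delta)$ of $B^i$. Thus, (iii) gives:
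\begin{equation}\label{eq:layers}
a(s)\leq\Psi(\delta)\big(a(2s)+a(4s)\big),\qquad\sum r_i^2\leq C\big(a(2s)+a(4s)\big).
\end{equation}
As this also holds at the previous stages, $\Ha(O\cap\{J>s/32\})\leq C$.

\underline{Step 3.} For $t\in[s/4,s]$, set $W\coloneqq\phi\chi(8J)+1_O\big(\chi(J/t)-\chi(8J)\big)$. The bracket is a quasicontinuous Sobolev function vanishing on $\partial O$, so $W\in W^{1,2}$. By Step 2 and \eqref{eq:top}, $W$ is tame. On $O$, we have $W=\chi(J/t)$. Outside $O$, all the terms of \eqref{eq:GB} are controlled by \eqref{eq:top}. Therefore:
$$
\int_{O\cap\{t<J<2t\}}|\nabla\log J|^2dA+\int_{O\cap\{J>2t\}}|\nabla\tau|^2dA\leq C\delta_1^{3/2}+\Psi(\eps)\leq\delta_1.
$$
This completes the induction.

By \eqref{eq:layers}, $a(s)$ decays geometrically. This bounds the integral of $\theta^{\pm8}$. Since the balls $B^i$ cover $O\cap\{J=0\}$, it also shows that this set is $\Ha$-negligible. Hence, good points are dense in $O$. Goodness is a closed condition, because $J_{x,r}$ is bounded below for fixed $r$ at good points. Thus, all points of $O$ are good.
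\end{proof}

\subsection{Conformal coordinates}

\begin{proof}[Proof of Theorem \ref{th:eps}]
We may let $\delta$ and $\delta_1$ tend to $0$ with $\eps$, and we write $\Psi=\Psi(\eps)$. By \eqref{eq:inj}, $y$ is injective on $O$. It is open, by successive approximation using Lemma \ref{lem:good}(i) at all points and scales. The same lemma shows that $O$ is linearly locally contractible.

\underline{Uniformisation.} Every ball $B_r(x)$ with $x\in O$ and $r\leq1$ is $\Psi$-flat. Hence, Proposition \ref{prop:ind} applies to it after rescaling. We obtain:
$$
cr^2\leq\Ha(B_r(x))\leq Cr^2,\qquad\fint_{B_r(x)}(\theta/\theta_{x,r})^{\pm8}dA\leq C.
$$
By H\"older's inequality, the $(4/3,4/3)$-Poincar\'e inequality for $\m$ gives a $(1,16/9)$-Poincar\'e inequality for $\Ha$. Likewise, $W^{1,2}_\loc(\m)\subset W^{1,16/9}_\loc(\Ha)$ and $W^{1,2}_\loc(\Ha)\subset W^{1,4/3}_\loc(\m)$. So a bounded function vanishing on some set $\{J\leq s\}$ is in $W^{1,2}_\loc$ for one measure if and only if it is for the other.

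By Wildrick's theorem \cite{Wil}, a locally Ahlfors $2$-regular, linearly locally contractible surface is locally quasisymmetric to the unit disc $\Disc$, quantitatively. We thus get a quasisymmetric chart $z$ onto $\Disc$, defined on a set containing $B_c$, with $z(x_0)=0$. By \cite{HK,HKST}, $z$ preserves null sets and $W^{1,2}_\loc(\Ha)$, and $\Ha$ is locally an $A_\infty$ weight in this chart, with uniform constants. The metric becomes a measurable Riemannian metric of bounded distortion. By the measurable Riemann mapping theorem, we may assume that it is $e^{2u}|dz|^2$, and that $y$ preserves the orientation. In other words, $|Df|=e^u|\nabla f|$ and $dA=e^{2u}dz$. Set $\ell\coloneqq\log\theta$ and $v\coloneqq u+\ell/2$.

Let $\chi_k$ be the truncation of $2+k^{-1}\log J$ between $0$ and $1$. By \eqref{eq:ind}, $\chi_k$ increases to $1$ and $\|D\chi_k\|_2\to0$. Using these functions to remove $\{J=0\}$, we see that $\ell$ and $\tau$ are in $W^{1,2}(\Disc)$, with energy $\Psi$, and that $\Delta_0y+D\ell\cdot Dy=0$. By \eqref{eq:ind} and the Sobolev inequality, the set where $\log J$ differs from its median by more than $k$ has measure $O(k^{-4})$. Summing over the layers, we get $\log J\in W^{1,1}$ and $\|D\log J\|_1\leq\Psi$.

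\underline{The conformal factor.} The function $F\coloneqq\partial_zy_1$ lies in $L^p_\loc$ for some $p>2$ and satisfies $|\partial_{\bar z}F|\leq|D\ell||F|$. Hence, $F=e^fH$, where $f$ is the Cauchy transform of $\partial_{\bar z}F/F$, $\|Df\|_2\leq\Psi$, and $H$ is holomorphic.

We claim that $H$ has no zeros. On almost every circle, $f$ and $\tau$ are continuous, so $y$ restricts to a regular simple $C^1$ curve. Its tangent is homotopic to $F$ times the tangent of the circle. Its rotation index is therefore $1$ plus the number of zeros enclosed, and the claim follows from Hopf's Umlaufsatz. Since $u=\log|Dy_1|-\lambda$, we obtain:
\begin{equation}\label{eq:v}
v=\log|H|+v_0-\tfrac12\log J,\qquad\|Dv_0\|_2\leq\Psi.
\end{equation}

We now apply \eqref{eq:frame} to $T=e^{-u}\xi$, where $\xi$ is a constant unit vector. The first two relations in \eqref{eq:structure} also hold for the Euclidean metric, with $-d\vartheta$ and $\log|Dy_1|$ in place of $\omega$ and $\lambda$. Subtracting, we get $\omega^T=*du$. Hence, \eqref{eq:frame} becomes \eqref{eq:weak}, for tame $W\geq0$.

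Take $W=\zeta\chi_k$, where $\zeta\geq0$ is smooth with compact support. By \eqref{eq:v} and $D\chi_k\cdot D\log J\geq0$, we have:
\begin{equation}\label{eq:sign}
\limsup_{k\to\infty}\int\zeta\,D\chi_k\cdot Dv\,dz\leq0.
\end{equation}
Adding \eqref{eq:weak} for two orthogonal directions and letting $k\to\infty$, we obtain \eqref{eq:trace}. By \eqref{eq:v}, $\mu(\frac12\Disc)\leq\Psi$. The $A_\infty$ property bounds $v$ in $BMO$, so the harmonic part of $v$ in $\frac12\Disc$ has bounded gradient near $0$. Therefore, by (P1), $\|Dv\|_{2,\infty}$ is as small as we wish on a disc $2\Disc'$ around $0$ of definite radius.

\underline{The weight.} The functional $W\mapsto\int DW\cdot Dv-KWe^{2u}$ is nonnegative on tame functions $W\geq0$. So its value at $\zeta\chi_k$ increases with $k$, and it is at most $\int\zeta\,d\mu$ by \eqref{eq:sign}. Using \eqref{eq:weak} in all directions, \eqref{eq:trace}, and $\curl D\ell=0$, we get:
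\begin{equation}\label{eq:korn}
|\mathsf E(\chi_kD\ell)|\leq C\big(\mu+|Dv||\chi_kD\ell|+|D\chi_k||D\ell|\big).
\end{equation}
The right-hand side is locally finite, because $\chi_kDv\in L^2_\loc$. Apply (P2) to $\zeta\chi_kD\ell$, where $\zeta$ is a cut-off function between $\Disc'$ and $2\Disc'$. We absorb the middle term by (P1) and let $k\to\infty$. This yields $\|D\ell\|_{L^{2,1}(\Disc')}\leq\Psi$.

In particular, $\ell$ is continuous on $\Disc'$, with oscillation $\Psi$. We can now let $k\to\infty$ in \eqref{eq:weak}, using \eqref{eq:sign}. Thus, $(v,\ell)$ is admissible. By Lemma \ref{lem:dist} and the Sobolev-to-Lipschitz property, $\dist$ and $e^{2u}|dz|^2$ have the same locally $1$-Lipschitz functions, so the two distances agree locally.

Finally, choose $\rho$ such that $z(B_{2\rho})\subset\Disc'$. The area formula gives $\int_{\{|y|<\rho\}}\theta\,dy=\int_{\{|y|<\rho\}}J\,d\m=\pi\rho^2\pm\Psi$. Hence, $|\ell|\leq\Psi$ on $B_\rho$.
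\end{proof}

\section{The remaining interior points}\label{sec:int}

By \cite{BD}, $X$ is a surface with boundary. We denote $\mathring X$ its interior, $\Omega\subset\mathring X$ its largest admissible open subset, and $S\coloneqq\mathring X\setminus\Omega$. By Theorem \ref{th:eps}, $\Omega$ contains every regular point, so it has full measure. Our goal is to prove that $S$ is empty. We work in a small topological disc around a point $p\in S$, and constants may now depend on $X$ and $p$.

\subsection{Absence of splitting}

\begin{Lemma}\label{lem:nosplit}
If $p_i\in S$ converge in $\mathring X$ and $r_i\to0$, then no limit of $(X,r_i^{-1}\dist,p_i)$ splits off a line.
\end{Lemma}

\begin{proof}
Assume that the limit is $\R\times Z$. By (R1), $\dim Z\leq1$. If $Z$ is a line or a circle, then its measure is uniform by the splitting theorem. So $p_i\in\Omega$ for large $i$, by Theorem \ref{th:eps}, which is a contradiction.

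If $Z$ has an endpoint, then the limit contains a Euclidean half-disc. Choose continuous GH approximations $F_i$, with values in $\R^2$, from balls of $\mathring X$ to this half-disc. By Theorem \ref{th:eps}, we can modify $F_i$ near a regular point, so that some value has exactly one preimage, near which $F_i$ is a homeomorphism. The map $F_i$ is proper over a slightly smaller full disc. Its degree modulo $2$ is $1$ at this value and $0$ in the missing half, which is absurd.

Finally, assume that $Z$ is a point, and fix a small $\eta>0$. A space that is $\eta$-close to $(\R,0)$ at all scales $\geq1$ has two ends, so it contains a line. If some $(X,p_i)$ is $\eta$-close to $\R$ at all scales $\leq r_i$, then all tangent cones at $p_i$ split. By the previous cases, $p_i$ is $1$-regular, contradicting (R1). Otherwise, we rescale by the largest scale $s_i\leq r_i$ at which the distance to $\R$ is $\eta$. The limit splits and is not $\R$, which we have excluded.
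\end{proof}

In particular, short geodesics with endpoints in $\Omega$ lie in $\Omega$.

\begin{Notation}
Let $V\coloneqq\theta^{-1}\Ha|_\Omega=\theta^{-2}\m$. Given a loop $\gamma$, we denote $L(\gamma)$ its length, $\mathrm{in}(\gamma)$ the set of points around which it winds an odd number of times, and $V(\gamma)\coloneqq V(\mathrm{in}(\gamma))$. A \emph{plateau function} is a compactly supported Lipschitz function $\eta\geq0$ that is locally constant near $S$. We set $L(\eta)\coloneqq\int|\nabla\eta|\,dA$.
\end{Notation}

If $\gamma\subset\Omega$, then, for large $k$, the functions $\min\{1,k\,\dist(\cdot,X\setminus\mathrm{in}(\gamma))\}$ are plateau functions. They increase to $1_{\mathrm{in}(\gamma)}$, and they satisfy $L\leq CL(\gamma)$ with a universal constant, by (P3).

\begin{Lemma}\label{lem:plateau}
(i) There are arbitrarily short loops $\gamma\subset\Omega$ with $p\in\mathrm{in}(\gamma)$. Hence, there are plateau functions $\eta\leq1$, equal to $1$ near $p$, whose support and $L(\eta)$ are arbitrarily small.

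(ii) If $\Delta f$ is Lipschitz, then $|\nabla f|$ tends to $0$ at every point of $S$.
\end{Lemma}

\begin{proof}
(i) Approximate a small circle around $p$ by a geodesic polygon with vertices in $\Omega$, and join the first vertex to the others by geodesics. The resulting triangles lie in $\Omega$, and one of them has odd winding number around $p$.

(ii) By (R2) and (R4), the upper limit of $|\nabla f|^2$ at a point is its Lebesgue value. If it is positive, then the tangent cones split by (R3), contradicting Lemma \ref{lem:nosplit}.
\end{proof}

\subsection{An upper bound for the density}

\begin{Lemma}\label{lem:angle}
Let $x\in\Omega$ and finitely many balls $B^i=B_{r_i}(x_i)$ be close to $p$. Assume that $3B^i\subset\Omega$, $4r_i\leq\dist(x,x_i)\leq\Lambda r_i$, $\Ha(B^i)\geq r_i^2$, and $\theta_i/2\leq\theta\leq2\theta_i$ on $3B^i$. If no geodesic starting at $x$ meets two of the closed balls, then $\sum_i\theta(x)/\theta_i\leq C(\Lambda)$.
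\end{Lemma}

\begin{proof}
The geodesics from $x$ to the closed balls fill a compact subset of $\Omega$. We apply Proposition \ref{prop:smooth} on a neighbourhood of it. Shortest paths for $g_k$ subconverge to geodesics, so it suffices to argue in the smooth case. If $j>0$ is a Jacobi field along a unit speed geodesic, then $h\coloneqq\theta j$ satisfies:
\begin{equation}\label{eq:jacobi}
(h'/\theta^2)'=-(K_g-\ell''+\ell'^2)\,h/\theta^2\leq Ch/\theta^2,\qquad(h^{1/(N-1)})''\leq Ch^{1/(N-1)}.
\end{equation}
Consider a minimising geodesic from $x'\in B^i$ to $x$, with $j(0)=0$ and $j'(0)=1$. The first inequality gives $h(r_i)\leq C\theta_ir_i$. The second one then gives $\theta(x)j(x)\leq C(\Lambda)\theta_ir_i$. As the Wronskian is constant, $j(x)$ is also the value at $x'$ of the Jacobian of polar coordinates centred at $x$. Hence, the directions at $x$ that reach $B^i$ minimally have measure at least $c(\Lambda)\theta(x)/\theta_i$. These sets of directions are disjoint.
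\end{proof}

Applying the lemma to one fixed ball, we see that $\theta$ is bounded above near $p$.

\subsection{A linear isoperimetric inequality}

\begin{Proposition}\label{prop:cheeger}
The measure $V$ is finite near $p$, and $V(\gamma_i)=o(L(\gamma_i))$ whenever rectifiable loops $\gamma_i$ converge to $p$.
\end{Proposition}

\begin{proof}
Write $B_r=B_r(p)$, and fix $R$ so small that the first Dirichlet eigenvalue of $B_R$ exceeds $|K|+1$. Let $\Gamma$ be the Dirichlet Green function of $-\Delta-|K|$ on $B_R$. Let $\mathsf H$ be the closure in $H^{1,2}_H$ of the bounded fields with compact support in $B_R\cap\Omega$. If $Y\in\mathsf H$, then $|Y|\in W^{1,2}_0(B_R)$, so $Q$ is coercive on $\mathsf H$ by \eqref{eq:bochner}. Given a plateau function $\eta$ supported in $B_{R/16}$, define $Y\in\mathsf H$ by:
\begin{equation}\label{eq:EL}
Q(Y,Z)=\int Z^\flat\wedge d\eta\qquad\text{for all }Z\in\mathsf H.
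\end{equation}
If $Z$ has compact support in $\Omega$, then the right-hand side is $\int\eta\curl Z\,dA$, by Stokes' formula. We set $a\coloneqq\dv Y$ and $\psi\coloneqq\theta\curl Y-\eta$.

\underline{Step 1: bounds on $Y$.} For a function $\rho$, we have the identity:
$$
Q(\rho Y)-\int|\nabla(\rho Y)|^2d\m=Q(Y,\rho^2Y)-\int\langle\nabla Y,\nabla(\rho^2Y)\rangle\,d\m.
$$
Combining it with \eqref{eq:bochner} and \eqref{eq:EL}, we obtain:
\begin{equation}\label{eq:kato}
\tfrac12\Delta|Y|^2\geq|\nabla Y|^2+q^{-1}\langle b,Y\rangle^2+K|Y|^2-\theta^{-1}|\nabla\eta||Y|.
\end{equation}
This holds when tested against $\zeta^2(t+|Y|^2)^{-s}$, for $\zeta$ Lipschitz, $t>0$, and $s\geq1/2$, or $s=0$ where $Y$ is bounded. In particular, $\Delta|Y|\geq K|Y|-\theta^{-1}|\nabla\eta|$, so:
\begin{equation}\label{eq:green}
|Y|(x)\leq\int\Gamma(x,\cdot)|\nabla\eta|\,dA.
\end{equation}
Thus, $Y$ is bounded, and $|Y|\leq CL(\eta)$ outside $B_{R/8}$. Testing \eqref{eq:EL} with $\zeta^2Y$, we see that $a$ and $\curl Y$ are $O(L(\eta))$ in $L^2_\loc(B_R\setminus\overline B_{R/8})$.

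\underline{Step 2: bounds on $a$ and $\psi$.} Let $f=\phi(f_1)f_2$, where $\phi$ is smooth, $\Delta f_1$ and $\Delta f_2$ are Lipschitz, and $\phi(f_1)$ is a cut-off function with compact support in $B_R$. By Lemma \ref{lem:plateau}(ii), $\nabla f$ tends to $0$ on $S$. Cutting it off where its norm is small and using (R4), we see that $\nabla f\in\mathsf H$. Since $\int df\wedge d\eta=0$, \eqref{eq:EL} gives $\int a\Delta f\,d\m=0$. This extends by density to every $f_2\in D(\Delta)$. By duality, $\phi(f_1)a\in W^{1,2}$. Hence, $a$ is harmonic on the whole of $B_R$. By Step 1 and (R2), $|a|+|\nabla a|\leq CL(\eta)$ on $B_{R/2}$.

Next, take $Z=\zeta\nabla f$, with $\zeta$ smooth and supported in an admissible chart. We get $\int\psi\,d\zeta\wedge df=\int\zeta\langle\nabla a,\nabla f\rangle\,d\m$, first for test functions $f$, and then for $f\in W^{1,2}$. Choosing coordinate functions, we find $|\nabla\psi|=\theta|\nabla a|$ on $\Omega$. Recall that $\theta$ is bounded and that geodesics stay in $\Omega$. Using Step 1 again, we obtain:
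\begin{equation}\label{eq:apsi}
|a|+|\psi|\leq CL(\eta)\quad\text{on }B_{R/4}.
\end{equation}

\underline{Step 3: $V$ is finite.} Choose $\eta$ as in Lemma \ref{lem:plateau}(i), so that $|\psi|\leq1/2$, and call $Y_0$ the associated field. On a small ball $B'$ around $p$, we have $\eta=1$, hence $\curl Y_0\geq1/2\theta$. Therefore, $V(B')<\infty$. By \eqref{eq:kato}, we also have:
\begin{equation}\label{eq:Y0}
\Delta|Y_0|^2\geq\theta^{-2}/4-C\quad\text{on }B'.
\end{equation}
Since $V$ is finite, Stokes' formula $\int\zeta\curl Z\,dA=\int Z^\flat\wedge d\zeta$ extends to all $Z\in\mathsf H$, for plateau functions $\zeta$ supported in $B'$.

\underline{Step 4.} We approximate loops by polygons in $\Omega$, and these by plateau functions. By Fatou's lemma, it remains to exclude plateau functions $\eta_i$, with supports shrinking to $p$, such that $L(\eta_i)=1$ and $\int\eta_i\,dV\geq2\eps>0$. Let $Y_i$ be the associated fields.

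Write $\nabla Y$ in a frame whose first vector is $Y/|Y|$. Its entries are $\partial_1|Y|$, $\partial_2|Y|$, $\partial_2|Y|+\curl Y$, and $a-\partial_1|Y|-\langle b,Y\rangle$. Setting $\kappa\coloneqq1-\frac1{2(N-1)}$, we deduce the refined Kato inequality:
$$
|\nabla Y|^2+q^{-1}\langle b,Y\rangle^2\geq(2-\kappa)|\nabla|Y||^2-a^2-(\curl Y)^2.
$$
Hence, by \eqref{eq:kato}, \eqref{eq:apsi}, and \eqref{eq:Y0}, the function $F_i\coloneqq(1+|Y_i|^2)^{\kappa/2}+C|Y_0|^2$ satisfies $(\Delta+|K|)F_i\geq-C$ on $B'\setminus\operatorname{supp}\eta_i$.

We claim that $\limsup_i\sup_U|Y_i|\leq C$ for every compact $U\subset B'\setminus\{p\}$, with $C$ independent of $U$. By \eqref{eq:green}, $\limsup|Y_i|\leq\Gamma(\cdot,p)$ locally uniformly away from $p$. By the Gaussian bounds, $\Gamma(\cdot,p)$ is either bounded or tends to $\infty$ at $p$. In the first case, the claim is clear. In the second case, fix $t>0$. Since $\kappa<1$, we have $F_i\leq t\Gamma(\cdot,p)$ on any small enough sphere around $p$, for large $i$. The maximum principle gives $F_i\leq t\Gamma(\cdot,p)+C$ outside this sphere. Letting $t\to0$ proves the claim.

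Finally, let $\zeta$ be as in Lemma \ref{lem:plateau}(i). For large $i$, we have:
$$
2\eps-CV(\operatorname{supp}\zeta)\leq\int\zeta(\eta_i+\psi_i)\,dV=\int\zeta\curl Y_i\,dA=\int Y_i^\flat\wedge d\zeta\leq CL(\zeta).
$$
This is a contradiction when $\operatorname{supp}\zeta$ and $L(\zeta)$ are small.
\end{proof}

\subsection{A lower bound for the density}

\begin{Proposition}\label{prop:iso}
There is $\lambda_0>0$ such that $L(\gamma)^2\geq\lambda_0V(\gamma)$ for all loops close to $p$. In particular, $\theta\geq c$ near $p$.
\end{Proposition}

\begin{proof}
The second statement follows from the first, applied to small loops around points of $\Omega$. By Lemma \ref{lem:plateau}(i), $p$ has a small compact neighbourhood $O$ with $\partial O\subset\Omega$. Fix $M>(|K|+1)\sup_O\theta^2$.

By Proposition \ref{prop:cheeger}, (P3), and compactness, $V(\gamma)=o(L(\gamma))$ uniformly for short loops in $O$. Choose $l$ so small that $MV(\gamma)^2\leq L(\gamma)^2/4$ when $L(\gamma)\leq l$, and that such loops stay in a compact subset of $\Omega$ if they meet $\partial O$. From now on, we only consider loops in $O$ of length at most $l$. Choose $\lambda_0$ so that $\lambda_0V(\gamma)\leq L(\gamma)^2/4$ if $L(\gamma)\geq l$ or if $\gamma$ meets $\partial O$.

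Assume that some loop satisfies $L^2<\lambda_0V$. Set:
$$
\Phi_\lambda(t)\coloneqq\Big(\frac{\lambda t^2}{t+a}+Mt^2\Big)^{1/2},\qquad\rho(\lambda)\coloneqq\inf_\gamma\frac{L(\gamma)}{\Phi_\lambda(V(\gamma))}.
$$
For small $a>0$, we have $\rho(\lambda_0)<1$. Since $\rho$ is continuous and $\rho(0)\geq2$, there is $\lambda\in(0,\lambda_0)$ with $\rho(\lambda)=1$. The function $\Phi_\lambda$ is increasing, Lipschitz, and strictly subadditive, and $(\Phi_\lambda^2)''\geq2M$.

The ratio tends to $\infty$ as $L\to0$. Moreover, $V(\gamma)$ is continuous under uniform convergence with bounded length, because rectifiable curves are $V$-negligible. Hence, minimisers exist and form a compact set. By the choice of $l$ and $\lambda_0$, they are shorter than $l$ and avoid $\partial O$.

They also avoid $S$. Indeed, replacing an arc $\gamma|_{[-r,r]}$ of a unit speed minimiser by a geodesic changes $V$ by $o(r)$. Therefore, $\dist(\gamma(-r),\gamma(r))\geq2r-o(r)$, and the tangent cones at $\gamma(0)$ contain a line.

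Let $U\subset\Omega\cap O$ be a compact neighbourhood of the union of the minimisers, and apply Proposition \ref{prop:smooth}. Let $V_k$ be equal to $\theta_k^{-1}\vol_{g_k}$ on $U$ and to $V$ elsewhere. Minimise the corresponding ratio among loops in $U$. The minima $\rho_k$ tend to $1$, and the minimisers subconverge to minimisers of the original problem. So, for large $k$, a minimiser $\gamma$ is shorter than $l$ and lies in the interior of $U$. It is simple, since splitting it at a double point would improve the ratio by strict subadditivity.

We now drop the index $k$ and write $\Phi=\rho_k\Phi_\lambda$. The loop $\gamma$ is a local minimiser of $L-\Phi(V)$, and $L=\Phi(V)$. Hence, it is smooth, with geodesic curvature $k_g=\Phi'/\theta$. Moving it at unit speed along the outer normal $\nu$, we have:
$$
L''=-\int_\gamma K_g,\qquad V'=\int_\gamma\theta^{-1},\qquad V''=\int_\gamma\theta^{-1}(k_g-\partial_\nu\ell).
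$$
In addition, $\Hess\ell(\gamma',\gamma')=(\ell\circ\gamma)''+k_g\partial_\nu\ell$, so that $\int_\gamma(K_g-k_g\partial_\nu\ell)\geq-(|K|+1)L$. Therefore:
$$
0\leq L''-\Phi'V''-\Phi''V'^2\leq(|K|+1)L-\Phi'^2\int_\gamma\theta^{-2}-\Phi''\Big(\int_\gamma\theta^{-1}\Big)^2.
$$
We have $\Phi'^2+L\Phi''=(\Phi^2)''/2\geq\rho_k^2M$. By the Cauchy--Schwarz inequality, we deduce $\rho_k^2M\leq(|K|+1)\sup_\gamma\theta_k^2$. This contradicts the choice of $M$ for large $k$.
\end{proof}

\subsection{End of the proof}

\begin{Lemma}\label{lem:isolated}
The point $p$ is isolated in $S$.
\end{Lemma}

\begin{proof}
Assume that $p_i\in S$ and $0<r_i\coloneqq\dist(p,p_i)<r_{i-1}/100$. By Lemma \ref{lem:nosplit}, there is $c>0$ such that, for large $i$, no point of $B_{cr_i}(p_i)$ is the midpoint of a geodesic of length $r_i/2$.

Passing to a subsequence, $(X,r_i^{-1}\dist,p,p_i)$ converges to a space with two distinct marked points. By the same lemma, neither of them is $1$-regular, so the limit has dimension $2$. Choose a regular point close to the second marked point. By Theorem \ref{th:eps}, we obtain balls $B^i$, compactly contained in $B_{cr_i}(p_i)$, to which Lemma \ref{lem:angle} applies with a fixed $\Lambda$. Indeed, given $n$ of these balls and $x\in\Omega$ close enough to $p$, no geodesic from $x$ meets two of them, by the choice of $c$. Since $c\leq\theta\leq C$, this bounds $n$, which is absurd.
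\end{proof}

\begin{Proposition}\label{prop:empty}
The set $S$ is empty.
\end{Proposition}

\begin{proof}
Let $p\in S$. We know that $p$ is isolated and that $c\leq\theta\leq C$ near $p$. Use the first inequality in \eqref{eq:jacobi} along geodesics starting at points that tend to $p$, after smoothing as in Lemma \ref{lem:angle}. We get $\Ha(B_r(p))\leq Cr^2$. Hence, $p$ has zero capacity, and a punctured neighbourhood of $p$ is conformal to $\Disc\setminus\{0\}$. We will show that the admissible pair $(v,\ell)$ extends across $0$. Denote $A_j\coloneqq\{2^{-j-1}<|z|<2^{-j}\}$.

\underline{The curvature is finite.} The uniformly elliptic system $dF_2=\theta*dF_1$ has a quasiconformal solution $F$ on $\Disc$, and the logarithm of its Jacobian is locally in $BMO$ \cite{AIM}. Since $p$ has zero capacity, $F_1$ is harmonic near $p$ in $X$, hence Lipschitz. Therefore:
\begin{equation}\label{eq:DF}
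|DF|\leq Ce^v,
\end{equation}
and the mean of $v$ on $A_j$ is at least $-Cj$. If $\mu$ had infinite mass near $0$, these means would tend to $-\infty$ superlinearly. So $\mu$ is finite, and $D\ell\in L^2$ by \eqref{eq:trace}.

As $e^{2v}\in L^1$, the mean of $|v|$ on $A_j$ is $O(j)$. Consequently, $v=(\alpha-1)\log|z|+v_1$, where $\Delta_0v_1$ is a measure on $\Disc$ with no atom at $0$. By Proposition \ref{prop:iso} and the Cauchy--Schwarz inequality, $a(r)\coloneqq\int_{|z|<r}e^{2v}$ satisfies $ra'\geq ca$. Hence, $a(r)\leq Cr^c$, and $\alpha>0$ by Jensen's inequality.

\underline{The weight is continuous.} On sectors, we use the coordinate $w=z^\alpha$, in which $v$ is replaced by $v_1$ up to a constant. Let $\chi$ be a radial cut-off function, equal to $1$ on $A_{j_0},\dots,A_{j_1}$ and to $0$ beyond the two adjacent annuli. Set $B\coloneqq\chi D_w\ell$ and $\beta_j\coloneqq\|\chi D\ell\|_{L^{2,1}(A_j)}$. By scale invariance, $\beta_j$ can be computed in either coordinate, up to a constant. Applying (P2) to each dyadic piece of finitely many sectors, we get:
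$$
\sum_j\beta_j\leq C\int d|\mathsf EB|+C\int\frac{|B|}{|w|}\,dw\leq C\int d|\mathsf EB|.
$$
Let us justify the second inequality on $\Sigma=\{|\arg w|<\pi/8\}$. For $\xi=e^{\pm i\pi/4}$, the derivative of $B^\perp\cdot\xi$ in the direction $\xi$ is bounded by $C|\mathsf EB|$. We integrate it along half-lines of direction $\xi$, which stay in $\{|\arg w|<\pi/4\}$. It remains to note that the integral of $1/|w|$ over the intersection of $\Sigma$ with any line of direction $\xi$ is bounded.

On the other hand, as in \eqref{eq:korn}:
$$
\int d|\mathsf EB|\leq C+C\sup_{j\geq j_0-1}\|Dv_1\|_{L^{2,\infty}(A_j)}\sum_j\beta_j.
$$
The supremum is small for large $j_0$, by (P1). We absorb the last term and let $j_1\to\infty$. Thus, $D\ell\in L^{2,1}$ near $0$, and $\ell$ is continuous at $0$.

\underline{Conclusion.} After dividing $F_2$ by $\theta(p)$, the dilatation of $F$ tends to $1$ at $0$. Hence, for every $t>0$, the image of $\{|z|<r\}$ has area at least $c\,r^{2+t}$. By \eqref{eq:DF} and (P1), this area is at most $Cr^{2\alpha-t}$. Therefore, $\alpha\leq1$, and the atom $2\pi(1-\alpha)$ of $-\Delta_0v$ lies in $[0,2\pi)$. It follows that \eqref{eq:sign} holds for standard cut-off functions around $0$, so \eqref{eq:weak} extends to $\Disc$. The two length distances agree locally away from $p$, hence near $p$. Thus, $p\in\Omega$, which is a contradiction.
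\end{proof}

\begin{proof}[Proof of Theorem \ref{th:adm}]
The first statement is Proposition \ref{prop:empty}. With Lemma \ref{lem:dim}, it gives the direct part of the second one. The converse follows from Proposition \ref{prop:smooth} and the stability of the $\RCD$ condition.
\end{proof}

\section{Approximation by smooth spaces}\label{sec:approx}

If $\partial X$ is empty, then Theorem \ref{th:smooth} follows from Theorem \ref{th:adm} and Proposition \ref{prop:smooth}. Otherwise, we have to find convex curves in the interior that are close to $\partial X$.

\subsection{Surfaces with boundary}

We use two more results. The first is Deng's theorem \cite{Deng} that tangent cones vary continuously in the interior of a geodesic. It implies that the regular points form a closed subset of this interior. By Theorems \ref{th:adm} and \ref{th:eps}, an interior point of a geodesic is regular if and only if it lies in $\mathring X$. We recover the following dichotomy from \cite{BD}:
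\begin{equation}\label{eq:dichotomy}
\text{the interior of a geodesic lies either in }\mathring X\text{ or in }\partial X.
\end{equation}

The second is the time change theorem of Han and Sturm \cite{HS}. If $w$ is Lipschitz with bounded Laplacian and $N'>N$, then multiplying lengths by $e^w$ and the measure by $e^{2w}$ gives an $\RCD(K',N')$-space $X_w$, where:
$$
K'=\operatorname{ess\,inf}\,e^{-2w}\big(K-\Delta w-C(N,N')|\nabla w|^2\big).
$$

Set $\Lambda=|K|+2$ and $w\coloneqq\Lambda(1-\Delta)^{-1}\phi$, where $\phi\colon X\to[0,1]$ is Lipschitz and equal to $1$ near $\partial X$. Since $\m(\partial X)=0$, the support of $\phi$ can have arbitrarily small measure. By the heat kernel bounds, $w$ and $|\nabla w|$ are then uniformly small. Moreover, $\Delta w\leq w$ everywhere, and $\Delta e^w\leq(1-\Lambda)e^w$ near $\partial X$. Thus, $X_w$ is close to $X$, and we can take $N'=N+\eps$ and $K'\geq K-\eps/2$.

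\begin{Lemma}\label{lem:collar}
Let $Z$ be a closed collar of a component of $\partial X$. The shortest loops of $X_w$ among those in $Z$ that generate $\pi_1(Z)$ do not meet $\partial X$.
\end{Lemma}

\begin{proof}
Let $\gamma$ be such a loop, with length $L$, and assume that it meets $\partial X$. Near $\partial X$ it is a local geodesic, so $\gamma\subset\partial X$ by \eqref{eq:dichotomy}. A loop of degree $n$ in an annulus has length at least $nL$, by cutting at self-intersections. Hence, $\gamma$ lifts to a line in the universal cover of $Z$. Its Busemann function $f$ increases by $L$ under the deck transformation, and $|\nabla f|\leq e^w$ near $\partial X$, in the original metric.

Divide $\gamma$ into short arcs $\gamma_i$. Let $f_i$ be a Lipschitz function on $X$ that agrees with a branch of $f$ near $\gamma_i$. Near a common endpoint, $f_i-f_{i+1}$ is constant. By the Gaussian bounds, the increments of $P_tf_i$ along the arcs $\gamma_i$ therefore add up to $L+o(t)$. On the other hand, the Bakry--\'Emery estimate \cite{Sav} gives, near $\gamma_i$:
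$$
|\nabla P_tf_i|\leq e^{-Kt}P_t|\nabla f_i|\leq e^{-Kt}P_te^w+o(t)\leq(1-t)e^w+o(t).
$$
Integrating along $\gamma$, we get $L\leq(1-t)L+o(t)$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:smooth}]
We replace $X$ by $X_w$. Its interior is $(K',N')$-admissible. Let $O\subset\mathring X$ be a smooth compact subsurface whose complement is a union of collars. By Lemma \ref{lem:collar}, the shortest generating loops of these collars fill a compact subset of $\mathring X$. Choose a larger compact subsurface $U\subset\mathring X$ of the same kind, containing this subset in its interior, and apply Proposition \ref{prop:smooth}.

Let $O_k$ be smooth subsurfaces that increase slowly to the interior of $O$. In each component of $U\setminus\mathring O_k$, take a shortest generating loop for $g_k$. These loops subconverge to shortest loops of the collars, so they avoid $\partial U$ for large $k$. As solutions of a smooth obstacle problem, they are simple and $C^{1,1}$, and they only bend towards $O_k$. Thus, they bound a locally convex domain $\Sigma_k\supset O_k$ homeomorphic to $X$.

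We mollify its boundary, which then has geodesic curvature at least $-o(1)$. We then multiply $g_k$ by $e^{tf}$, where $t$ is small and $f$ is a smooth function with positive outward derivative. The boundary becomes strictly convex, and $\Ric_{N'}\geq K-\eps$.

It remains to compare $\Sigma_k$ with $X$. Let $Z\subset\mathring X$ be compact, with $\m(X\setminus Z)$ small. By \eqref{eq:dichotomy}, the geodesics between points of $Z$ fill a compact subset of $\mathring X$. If $O$ contains it in its interior, then the distance of $\Sigma_k$ converges uniformly to $\dist$ on $Z$. The measures converge as well, and $\Sigma_k\setminus Z$ has small measure. By (R5), $Z$ is almost dense in both spaces.
\end{proof}

\subsection{Ricci limits}

\begin{proof}[Proof of Theorem \ref{th:limit}]
By the previous proof, it suffices to approximate a smooth weighted surface with strictly convex boundary and $\Ric_{N'}\geq K'$, where $N'<n$, by manifolds with $\Ric\geq K'$. Set $k\coloneqq n-2\geq2$. The Ricci tensor of $g+F^2g_{\mathbb S^k}$ has no mixed terms. Its horizontal part and its vertical eigenvalue are:
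\begin{equation}\label{eq:warp}
K_g\,g-k\frac{\Hess F}{F},\qquad(k-1)\frac{1-|\nabla F|^2}{F^2}-\frac{\Delta_gF}{F}.
\end{equation}
If the boundary is empty, take $F=\eps\theta^{1/k}$. The first expression is $\Ric_n\geq K'$, and the second one tends to $\infty$ as $\eps\to0$. This proves the theorem in that case.

Otherwise, write $g=dt^2+j(t,s)^2ds^2$ near the boundary, with $\partial_tj\leq-c$ for $t\leq2t_1$. Let $\psi(t)$ be concave, proportional to $\sqrt t$ for $t\leq t_1$, and equal to $1$ for $t\geq2t_1$. Then $\Hess\psi\leq0$. Set $a\coloneqq n-N'<k$ and $f\coloneqq(\theta\psi^a)^{1/k}$. By the Cauchy--Schwarz inequality:
\begin{equation}\label{eq:hor}
K_g\,g-k\Hess f/f\geq\Ric_{N'}-a\Hess\psi/\psi\geq K'g.
\end{equation}

Given $t_0\ll t_1$, replace $j(t,s)$ by $j(\sigma(t),s)$. Here, $\sigma$ is smooth, even, and convex, $\sigma(t)=t$ for $t\geq t_0$, and $\sigma'(t)\geq t/t_0$ on $[0,t_0]$. On $\{t\leq t_0\}$, the new metric satisfies $K_g\geq-C$, $\Ric_{N'}\geq-C$, and $-\Hess\psi/\psi\geq c/t_0$, with constants independent of $t_0$. Hence, the lower bound in \eqref{eq:hor} persists. For large $M$ and small $t$, the function $f_0\coloneqq t-Mt^3$ satisfies the same lower bound.

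Let $\Phi$ be a smooth, concave, nondecreasing, $1$-homogeneous function of two positive variables, equal to their minimum when their ratio is outside $[5/6,6/5]$. Its two partial derivatives add up to at most $1$. Set $F\coloneqq\Phi(f_0,\eps f)$ near the boundary and $F\coloneqq\eps f$ elsewhere. By concavity and homogeneity, the first expression in \eqref{eq:warp} is at least $K'g$. Taking its trace, we get $-\Delta_gF/F\geq-C(t_0)$.

Let $\eps$ be small. Since $a/2k<1/2$, we have $|\nabla(\eps f)|\leq3/4$ wherever $F$ depends on $\eps f$. Where $F=\eps f$, the second expression in \eqref{eq:warp} is therefore large. Elsewhere, $|\nabla F|\leq1-3Mt^2$ and $F\leq t$, so it is at least $3M-C(t_0)\geq K'$.

Since $f_0$ is odd with $f_0'(0)=1$ and the metric is even in $t$, collapsing the spheres over the boundary produces a smooth closed manifold. As $\eps\to0$, it converges to the surface with the measure $\theta\psi^a\vol_g$, after rescaling the volume. We conclude by letting $t_1\to0$.
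\end{proof}

\section{Moduli spaces}\label{sec:moduli}

Let $(X,\dist,\m)$ be an $\RCD(0,N)$-space homeomorphic to a closed surface. By Theorem \ref{th:adm}, its density $\theta$ is continuous and positive.

\begin{Notation}
Set $a\coloneqq1+1/q$ and, for $t\in[0,1]$, $\theta_t\coloneqq((1-t)\theta^a+t)^{1/a}$. We denote $X_t=(X,\dist_t,\m)$ the space obtained by multiplying lengths by $(\theta/\theta_t)^{1/2}$, without changing the measure.
\end{Notation}

\begin{Lemma}
Each $X_t$ is an $\RCD(0,N)$-space, and $X_1$ is an $\RCD(0,2)$-space.
\end{Lemma}

\begin{proof}
In an admissible chart, $X_t$ is given by the pair $(v,\log\theta_t)$. Writing $\varphi=\theta^a$, we have:
$$
a\varphi\,\mathcal R(v,\ell)=\Big(-a\varphi\,\Delta_0v-\frac{|D\varphi|^2}{2(N-1)\varphi}\Big)I-\big(D^2\varphi-Dv\otimes D\varphi-D\varphi\otimes Dv\big)^\circ.
$$
This computation is legitimate, since \eqref{eq:weak} extends to test functions with gradient in $L^{2,1}$. The right-hand side is concave in $\varphi$, and it is nonnegative for $\varphi=1$ by \eqref{eq:trace}. Hence, $X_t$ is admissible, and Theorem \ref{th:adm} applies. For $t=1$, the weight is constant, and Proposition \ref{prop:smooth} approximates $X_1$ by unweighted surfaces.
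\end{proof}

\begin{Proposition}\label{prop:cont}
The map $(t,X)\mapsto X_t$ is continuous in the mGH topology.
\end{Proposition}

\begin{proof}
Let $X^i\to X$ and $t_i\to t$. Fix $\eta>0$, and let $\eps$ be given by Theorem \ref{th:eps}. By (P3), every point of $X$ outside a finite set $P$ of cone points is the centre of an $\eps/2$-flat ball. The corresponding balls of $X^i$ are $\eps$-flat for large $i$. Hence, over any compact subset of $X\setminus P$ and for large $i$, the functions $\log\theta^i$ and $\log\theta$ differ by at most $3\eta$ at corresponding points. The same bound then holds for the logarithms of the conformal factors.

Let $Z$ be the complement of the $\rho$-neighbourhood of $P$, and let $Z^i\subset X^i$ be the corresponding set. The geodesics of $X_t$ between points of $Z$ avoid the cone points, so they fill a compact subset of $X\setminus P$. Lifting them to $X^i$, we obtain $\dist^i_{t_i}\leq e^{3\eta}\dist_t+o(1)$ on $Z^i$.

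Conversely, from a geodesic of $X^i_{t_i}$ between points of $Z^i$, we can extract at most $|P|+1$ arcs in $Z^i$, such that consecutive arcs end and start near the same point of $P$. This gives $\dist_t\leq e^{3\eta}\dist^i_{t_i}+C|P|\rho+o(1)$, where $C$ depends only on $X$.

The deformation does not change the measures, and $X^i\setminus Z^i$ has small measure when $\rho$ is small. By (R5), $Z^i$ is almost dense in $X^i_{t_i}$. We conclude by letting $i\to\infty$, then $\rho\to0$, and finally $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:moduli}]
Assume that $\M_{0,N}(X)$ is not empty. If $X$ is closed, then Proposition \ref{prop:cont} gives a homotopy from the identity of $\M_{0,N}(X)$ to a map with values in $\M_{0,2}(X)$. The latter space is contractible by \cite{Nav}, so the former is contractible too.

Otherwise, by Lemma \ref{lem:dim} and the classification in \cite{BD}, $X$ is a cylinder or a M\"obius band. Its universal cover is the product of $\R$ with an $\RCD(0,N-1)$-structure on a segment, called the soul. The generator of $\pi_1(X)$ acts by a translation, composed with the reflection of the soul in the case of the M\"obius band. We argue as in Section 5.2 of \cite{Nav}, using the continuity of the soul and Albanese maps \cite{MN}. The translation length and the soul identify $\M_{0,N}(X)$ with $\R_{>0}\times\M_{0,N-1}([0,1])$ for the cylinder, and with the subspace of symmetric densities for the M\"obius band. The linear contraction of concave functions in Section 4.2 of \cite{Nav} contracts both spaces.
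\end{proof}

\end{document}
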